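\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Constant nonlocal mean curvature and Delaunay ends]{Embedded Surfaces of Constant Nonlocal Mean Curvature with Delaunay Ends}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The known unbounded surfaces of nonzero constant nonlocal mean curvature are invariant under a translation. We construct connected, properly embedded examples in $\R^3$ with any number $k\geq3$ of ends, and examples of every genus, when the order $s$ is close to $1$. They come from a general theorem: a nondegenerate embedded constant mean curvature surface, whose $k$ ends are noncylindrical and point in different directions, gives rise to a $3k$-parameter family of surfaces of constant nonlocal mean curvature. Each end converges to a periodic surface of revolution. Unlike in the classical case, for $k\geq3$ the convergence is not exponential on all ends.
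\end{abstract}

\maketitle

\section{Introduction}

In 1841 Delaunay found the surfaces of revolution with constant mean curvature (CMC). The noncompact embedded ones are the cylinder and the periodic unduloids. In 1990 Kapouleas \cite{K} obtained embedded CMC surfaces with three or more ends. Other constructions followed, see \cite{MP}, \cite{MPP}, \cite{R} and \cite{T}, and Kusner, Mazzeo and Pollack \cite{KMP} described the moduli space of such surfaces. The theory rests on the following result.

\begin{theorem}[Korevaar--Kusner--Solomon, \cite{KKS}]\label{kks}
Each end of a properly embedded surface in $\R^3$ with finite topology and nonzero constant mean curvature converges exponentially to an unduloid or a cylinder.
\end{theorem}

For $s\in(0,1)$, the \emph{nonlocal mean curvature} of a smooth open set $E\subset\R^3$ at $x\in\partial E$ is
\begin{equation}\label{nmc}
H_s(x)=\mathrm{p.v.}\int_{\R^3}\frac{\mathbf 1_{E^c}(y)-\mathbf 1_E(y)}{|y-x|^{3+s}}\,dy .
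\end{equation}
It is the first variation of the fractional perimeter of Caffarelli, Roquejoffre and Savin \cite{CRS}. After normalization it tends to the mean curvature as $s\to1$, see \cite{AV}.

Cabr\'e, Fall, Sol\`a-Morales and Weth \cite{CFSW}, and Ciraolo, Figalli, Maggi and Novaga \cite{CFMN}, proved that bounded smooth sets with constant $H_s$ are balls. Delaunay's surfaces also have nonlocal counterparts.

\begin{theorem}[Cabr\'e--Fall--Weth, \cite{CFW1}]
For each $s\in(0,1)$, a branch of periodic surfaces of revolution with constant $H_s$ bifurcates from a straight cylinder.
\end{theorem}

Variational constructions of periodic examples are given in \cite{DDDV} and \cite{CCM}. There are also lattices of near-spheres \cite{CFW2} and multiply periodic perturbations of slabs \cite{MNT}. See \cite{F1} for a survey. As far as we know, all unbounded examples with nonzero constant in the literature are invariant under a translation. The nonlocal version of the problem solved by Kapouleas has remained open:
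\begin{center}
\begin{minipage}{10.5cm}
Find connected, properly embedded surfaces of constant nonlocal mean curvature with finite topology and at least three ends.
\end{minipage}
\end{center}

We solve this problem for $s$ close to $1$. Throughout, $H$ is the sum of the principal curvatures. We call a surface $\Sigma\subset\R^3$ \emph{admissible} if it is connected, noncompact and properly embedded, has finite topology and $H=1$, and its ends are noncylindrical and point in pairwise different directions. We denote its inclusion by $X_0$.

\medskip
\noindent{\bf Main Theorem.} {\it Let $\Sigma$ be an admissible nondegenerate surface with $k$ ends. There are $s_0<1$, $C>0$ and a ball $B\subset\R^{3k}$ centered at $0$ with the following property. For each $s\in(s_0,1)$ there are pairwise distinct, smooth, properly embedded surfaces $\Sigma_{s,\kappa}$, $\kappa\in B$, such that:
\begin{enumerate}
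\item[i)] $\Sigma_{s,\kappa}$ bounds a set with constant nonlocal mean curvature $\pi/(s(1-s))$;
\item[ii)] $\Sigma_{s,\kappa}=X(\Sigma)$ for an embedding $X$ with
$$\|d(X-X_0)\|_{C^{1,1/4}}+\sup\frac{|X-X_0|}{1+|X_0|}\leq C(1-s+|\kappa|);$$
\item[iii)] each end converges to a periodic surface of revolution with the same nonlocal mean curvature. At distance $t$ along the end, the difference is $O(t^{-s})$ in $C^{2,1/4}$.
\end{enumerate}}
\medskip

Nondegeneracy has its usual meaning.

\begin{definition}
A CMC surface is \emph{nondegenerate} if $\Delta u+|A|^2u=0$ has no nonzero solution in $L^2$.
\end{definition}

Gro\ss e-Brauckmann, Korevaar, Kusner, Ratzkin and Sullivan \cite{GKKRS} proved that all coplanar Alexandrov embedded CMC surfaces of genus zero with finitely many ends are nondegenerate. This includes those with three ends, called \emph{triunduloids}. By joining triunduloids we obtain enough admissible surfaces to deduce the following.

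\begin{theorem}\label{examples}
Suppose that $g=0$ and $k\geq3$, or that $g\geq1$ and $k=2g+4$. For all $s$ sufficiently close to $1$ there is a connected, smooth, properly embedded surface in $\R^3$ with genus $g$, with $k$ ends, and with constant positive nonlocal mean curvature.
\end{theorem}

The exponential convergence in Theorem \ref{kks} does not carry over to these surfaces.

\begin{theorem}\label{rate}
If $k\geq3$, then on at least one end of $\Sigma_{s,\kappa}$ the difference in {\rm iii)} is not $o(t^{-2-s})$ in $C^{2,1/4}$, however the end is parametrized.
\end{theorem}

The use of $1-s$ as a small parameter is due to D\'avila, del Pino and Wei \cite{DDW}, who constructed a nonlocal minimal catenoid in this way. Recently De Gaspari, Dipierro, Savin and Valdinoci \cite{DDSV} used barriers to approximate strictly stable minimal hypersurfaces in a ball by nonlocal ones. Our surfaces have infinite Morse index and need not have any symmetry. Our method gives no information for $s$ far from $1$.

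There are two difficulties. The first is that $H_s$ has order $1+s$, so it is a singular perturbation of $H$. We show that, after normalization, $H_s=S(H)+O(1-s)$, where $S$ is a linear operator with a uniformly bounded right inverse. The error is small in exactly the space on which this inverse acts, so the perturbation becomes regular.

The second is that the other ends contribute a term of size $t^{-2-s}$ to the equation on each end. The Jacobi operator loses two powers of $t$ on the low Fourier modes. A normal graph over a fixed periodic surface is therefore only controlled at the rate $t^{-s}$, which is too slow for the nonlinear terms. We avoid this by letting the position, direction and period of the periodic model vary slowly along the end.

The paper is organized as follows. Section \ref{prelim} contains the classical material and the linear theory with polynomial weights. Section \ref{local} compares $H_s$ with $H$. Section \ref{ends} constructs the periodic models and the slowly varying ends. Section \ref{main} proves the Main Theorem and Theorem \ref{rate}, and Section \ref{genus} proves Theorem \ref{examples}.

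\section{Preliminaries}\label{prelim}

\subsection{Notation}
We set
$$\sigma=1-s\in(0,1/4],\qquad \alpha=1/4,\qquad \beta=2+s .$$
The constants $c$, $C$, and those implicit in $O(\cdot)$, never depend on $s$. H\"older norms on noncompact surfaces are suprema of the norms on unit balls. The exterior normal is $\nu$, and $L=-\Delta-|A|^2$. The derivative of $H$ at a CMC surface along a vector field $V$ is $L(V\cdot\nu)$.

We allow maps into $\C^3$, with the dot product extended bilinearly. If $\mathrm{Re}\,z\cdot z>0$ we write $[z]=(z\cdot z)^{1/2}$. The nonlinear maps below are bounded, and their values at each point of the surface depend holomorphically on the argument. They are therefore holomorphic as maps into H\"older spaces, and Cauchy's inequalities bound their derivatives on smaller balls.

\begin{lemma}\label{ift}
Let $\cF(p,\xi)$ be a holomorphic map between complex Banach spaces, defined for $\|p\|,\|\xi\|<r$, with $\|\cF\|\leq M$ and $\cF(0,0)=0$. Let $G$ be a right inverse of $D_\xi\cF(0,0)$ with $\|G\|\leq M$. There are $r'>0$, depending only on $r$ and $M$, and a holomorphic map $f$ on $\|p\|<r'$ such that
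$$\cF(p,Gf(p))=0,\qquad \|f(p)\|\leq2\|\cF(p,0)\|.$$
If $\cF$ and $G$ preserve real elements, so does $f$.
\end{lemma}

\begin{proof}
By Cauchy's inequalities there is $r''$, depending only on $r$ and $M$, such that $f\mapsto f-\cF(p,Gf)$ has Lipschitz constant at most $1/2$ for $\|p\|,\|f\|\leq r''$. Choose $r'\leq r''$ so that $\|\cF(p,0)\|\leq r''/2$ for $\|p\|<r'$. The iterates starting from $f=0$ converge uniformly.
\end{proof}

\subsection{Unduloids}\label{und}
Let $\cC=\R\times\mathbb S^1$, with the metric $dt^2+d\theta^2$. The unduloid with $H=1$ and neck radius $r_0\in(0,1)$ is generated by the focus of a rolling ellipse with semimajor axis $1$ and eccentricity $1-r_0$. Its period $\ell$ is the perimeter of the ellipse, so $d\ell/dr_0>0$. We parametrize it by
$$D_\ell(t,\theta)=(r_\ell(t)\cos\theta,\,r_\ell(t)\sin\theta,\,\ell t).$$
Here $r_\ell<2$ is even, $1$-periodic and analytic in $(\ell,t)$. Its only critical points in a period are a nondegenerate minimum at $0$ and a nondegenerate maximum at $1/2$.

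Fix $v_0=\ell_0e_3$. For $v\in\C^3$ near $v_0$ choose $Q(v)\in SO(3,\C)$, holomorphic in $v$ and real for real $v$, with $Q(v_0)=I$ and $Q(v)e_3=v/[v]$. Then
$$D_v:=Q(v)D_{[v]}=tv+P_v(t,\theta),$$
where $P_v$ is $1$-periodic in $t$. We use the same notation near any other period vector, after a rotation. On $D_{v_0}$ we have the Jacobi fields
\begin{equation}\label{jac}
\phi_i=e_i\cdot\nu,\qquad \psi_i=\partial_{v_i}D_v\cdot\nu=t\phi_i+\varpi_i,\qquad \varpi_i=\partial_{v_i}P_v\cdot\nu .
\end{equation}
The functions $\phi_i\not\equiv0$ and $\varpi_i$ are periodic. For $i=1,2,3$ respectively, they are functions of $t$ multiplied by $\cos\theta$, $\sin\theta$ and $1$.

\subsection{Function spaces}
Let $\Sigma$ be admissible. By Theorem \ref{kks}, its $j$-th end has coordinates $(t,\theta)\in[0,\infty)\times\mathbb S^1$ in which
$$X_0=a_j+D_{v_j}+O(e^{-ct}),$$
with all derivatives. We fix a smooth metric $\hat g$ on $\Sigma$ equal to $dt^2+d\theta^2$ on the ends, and put $t=0$ on the compact core. We also fix a cutoff $\zeta(t)$, equal to $0$ for $t\leq1$ and to $1$ for $t\geq2$.

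The spaces $C^{m,\gamma}_\beta$ and $\cE^{m,\gamma}_\delta$ consist of the functions whose local $C^{m,\gamma}$ norms are $O((1+|t|)^{-\beta})$ and $O(e^{-\delta t})$, respectively. Let $\mathcal Y$ be the space of $C^4$ curves $y:[0,\infty)\to\C^3$ with
$$\|y\|=|y(0)|+|y'(0)|+\sup\,(1+t)^\beta\big(|y''|+|y'''|+|y''''|\big)<\infty .$$
Each such curve has asymptotic data $y^0,y^1\in\C^3$, bounded by $C\|y\|$, with
\begin{equation}\label{asy}
y(t)=y^0+ty^1+O(t^{-s}\|y\|),\qquad y'(t)=y^1+O(t^{-1-s}\|y\|).
\end{equation}

Our unknown will be $\xi=(w,y_1,\dots,y_k)$ in $\cB=C^{2,\alpha}_\beta(\Sigma)\times\mathcal Y^k$. We write $\cB_\delta$ for the space of those $\xi$ with $w\in\cE^{2,\alpha}_\delta$ and all $y_j$ affine. Define
$$\Lambda\xi=w+\sum_j\zeta\,\big(y_j+\partial_vP_{v_j}\,y_j'\big)\cdot\nu ,$$
where the $j$-th term is supported on the $j$-th end.

\subsection{The linearized operator}
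By \eqref{jac}, $\Lambda$ identifies $\cB_\delta$ with the sum of $\cE^{2,\alpha}_\delta$ and the $6k$-dimensional deficiency space of \cite{KMP}. In our notation the result of that paper reads as follows; see \cite[Section 3]{JP} for the H\"older setting.

\begin{theorem}[Kusner--Mazzeo--Pollack, \cite{KMP}]\label{kmp}
If $\Sigma$ is nondegenerate and $\delta>0$ is small, then $L\Lambda:\cB_\delta\to\cE^{0,\alpha}_\delta$ is surjective, and its kernel $\mathcal K$ has dimension $3k$. The nearby surfaces with $H=1$ form an analytic manifold with tangent space $\mathcal K$.
\end{theorem}

We need a version with polynomial weights.

\begin{lemma}\label{half}
Let $L$ be the Jacobi operator of $D_{v_0}$, and let $f\in C^{0,\alpha}_\beta(\cC)$ vanish for $t\leq0$. There are $w\in C^{2,\alpha}_\beta([0,\infty)\times\mathbb S^1)$ and $y\in\mathcal Y$, linear in $f$ and bounded by $C\|f\|$, such that
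$$L\big(w+(y+\partial_vP_{v_0}\,y')\cdot\nu\big)=f\qquad\text{for }t\geq0 .$$
\end{lemma}

\begin{proof}
Suppose first that $f$ contains only Fourier modes of order at least $2$ in $\theta$. Write $L=L_0-r^{-2}\partial_\theta^2$, with $r=r_{\ell_0}$. Since $\phi_1/\cos\theta>0$, the operator $L_0+r^{-2}$ is nonnegative. Hence $L\geq3r^{-2}\geq3/4$ on the modes in question, and $Lw=f$ has a solution in $H^1$. Testing with $e^{-2c|t-t_0|}\bar w$, for a small $c$, gives
$$\|e^{-c|t-t_0|}w\|_{L^2}\leq C\|e^{-c|t-t_0|}f\|_{L^2}\leq C(1+|t_0|)^{-\beta}\|f\| .$$
Schauder estimates finish this case, with $y=0$.

Now consider one of the three remaining modes. We drop the index $i$ and the angular factor, and assume $\|f\|=1$. The Wronskian of $\phi$ and $\psi$ is periodic. Variation of constants therefore gives a solution $u=A\phi+B\psi$ with
$$A'=-b\psi f,\qquad B'=b\phi f,\qquad A(\infty)=B(\infty)=0,$$
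where $b$ is periodic. Put $Y=A+tB$. Then
$$u=Y\phi+B\varpi,\qquad Y'-B=-b\varpi f=O(t^{-\beta}),\qquad B'=O(t^{-\beta}).$$
Let $y=\varrho*Y$, where $\varrho$ is a smooth even mollifier with compact support. Then $y'-B$ is $O(t^{-\beta})$. So are $y''=\varrho*B'+\varrho'*(Y'-B)$ and its derivatives. Since $\varrho$ is even, we also have
$$y(t)-Y(t)=\int\varrho(h)\big(-hB(t)+O(t^{-\beta})\big)\,dh=O(t^{-\beta}).$$
Thus $w=u-y\phi-y'\varpi$ is $O(t^{-\beta})$.

On $|t-t_0|\leq1$, the function $y\phi+y'\varpi$ differs by $O(t_0^{-\beta})$ in $C^3$ from the Jacobi field $(y(t_0)-t_0y'(t_0))\phi+y'(t_0)\psi$. So $Lw$ is bounded in $C^{0,\alpha}_\beta$, and Schauder estimates bound $w$ in $C^{2,\alpha}_\beta$.
\end{proof}

\begin{proposition}\label{lin}
If $\Sigma$ is nondegenerate, there is an operator $G_0:C^{0,\alpha}_\beta(\Sigma)\to\cB$, bounded independently of $s$, with $L\Lambda G_0=I$.
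\end{proposition}

\begin{proof}
Apply Lemma \ref{half} to $\zeta f$ on each end, obtaining $(w_j,y_j)$. Let $\xi=(\sum\zeta w_j,y_1,\dots,y_k)$. The normal and the Jacobi operator of $\Sigma$ converge exponentially to those of the unduloids. Hence $f-L\Lambda\xi$ is bounded in $\cE^{0,\alpha}_\delta$ by $C\|f\|$. Theorem \ref{kmp} removes this error.
\end{proof}

\section{Local Analysis}\label{local}

\subsection{The equation}
Let $(M,X_*)$ be either $(\Sigma,X_0)$ or $(\cC,D_{v_j})$, and let $d$ be the distance of the reference metric. We have
\begin{equation}\label{chord}
|X_*(p)-X_*(q)|\geq c\,d(p,q).
\end{equation}
For bounded $d(p,q)$ this holds because $\Sigma$ and the unduloids are embedded. For large $d(p,q)$ it holds because the ends have different directions.

Fix a small $\eta>0$, and let $\mathcal U$ be the set of maps $X:M\to\C^3$ with $\|d(X-X_*)\|_{C^{1,\alpha}}<\eta$. For $X\in\mathcal U$, the chords $z=X(q)-X(p)$ and $z_*=X_*(q)-X_*(p)$ satisfy
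\begin{equation}\label{chord2}
|z-z_*|\leq|z_*|/10,\qquad \mathrm{Re}\,z\cdot z\geq c\,d(p,q)^2 .
\end{equation}
In particular, the real elements of $\mathcal U$ are proper embeddings.

Consider the $2$-form
$$\Omega_x=[y-x]^{-3-s}\big((y_1-x_1)\,dy_2\wedge dy_3+\text{cyclic}\big).$$
It satisfies $d\Omega_x=-s[y-x]^{-3-s}dy_1\wedge dy_2\wedge dy_3$. Define
$$\cH_s[X](p)=\frac{2\sigma}{\pi}\int_MX^*\Omega_{X(p)} .$$
For real $X$, the divergence theorem turns \eqref{nmc} into $H_s=\frac2s\int X^*\Omega$. Therefore the equation $H_s=\pi/(s\sigma)$ is
\begin{equation}\label{eq}
\cH_s[X]=1 .
\end{equation}

\subsection{Riesz potentials of small order}
On $\R^2$ we have
$$I_\sigma f(x)=c_\sigma\int\frac{f(y)\,dy}{|x-y|^{2-\sigma}},\qquad (-\Delta)^{\sigma/2}u(x)=c_\sigma'\int\frac{u(x)-u(y)}{|x-y|^{2+\sigma}}\,dy .$$
Both constants are $\frac{\sigma}{2\pi}(1+O(\sigma))$, and $I_\sigma(-\Delta)^{\sigma/2}u=u$ for compactly supported $u\in C^{0,\alpha+\sigma}$. In what follows $h=y-x$ and $\omega=h/|h|$.

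\begin{lemma}\label{riesz}
Let $B$ be a fixed disc, and let $f$ and $u$ have compact support in $B$.
\begin{enumerate}
\item[a)] $\|I_\sigma f\|_{C^{0,\alpha+\sigma}(B)}\leq C\|f\|_{C^{0,\alpha}}$ and $\|(-\Delta)^{\sigma/2}u\|_{C^{0,\alpha}}\leq C\|u\|_{C^{0,\alpha+\sigma}}$.
\item[b)] Let $K(x,y)=K_0(y,\omega)+K_1(x,y)$ on $B\times B$. Suppose that $K_0$, $\nabla_yK_0$, $\partial_\omega K_0$, $\nabla_y\partial_\omega K_0$, $K_1/|h|$ and $\nabla_xK_1$ are bounded by $C$. Let $\bar K_0(y)$ be the mean of $K_0(y,\cdot)$. Then, in $C^{0,\alpha+\sigma}(B)$,
$$\sigma\int K(x,y)|h|^{\sigma-2}f(y)\,dy=2\pi I_\sigma(\bar K_0f)+O(\sigma\|f\|_{C^{0,\alpha}}).$$
\end{enumerate}
\end{lemma}

\begin{proof}
Normalize $f$ and $u$ to have norm $1$. We split each kernel by radial cutoffs into pieces $k_r$ supported at dyadic scales $r$, and compare the values at two points a distance $\tau$ apart. Note that $\nabla k_r$ has integral zero and that $1/4\leq\alpha+\sigma\leq1/2$.

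a) For $I_\sigma$, the pieces with $r\leq\tau$ have total mass $O(\tau^\sigma)$. They contribute $O(\tau^{\alpha+\sigma})$ to the difference. For $r>\tau$ we use $|\nabla k_r*f|\leq Cr^{\alpha+\sigma-1}$ and sum.

For $(-\Delta)^{\sigma/2}$, each piece with $r\leq\tau$ contributes $O(r^\alpha)$. The other pieces have total mass $O(\tau^{-\sigma})$, so the term containing $u(x)$ varies by $O(\tau^\alpha)$. For the term containing $u(y)$ we use $|\nabla k_r*u|\leq Cr^{\alpha-1}$ and sum. The supremum bounds follow by splitting at $r=1$.

b) The kernel $K_1|h|^{\sigma-2}$ is $O(|h|^{-1})$, and its $x$-gradient is $O(|h|^{-2})$. It produces a function with modulus of continuity $C\tau(1+|\log\tau|)$, which is bounded in $C^{0,1/2}$. The term $\bar K_0$ produces $(\sigma/c_\sigma)I_\sigma(\bar K_0f)$, which is handled by a).

In $K_0-\bar K_0$ we may replace the argument $y$ by $x$, because the difference satisfies the hypotheses on $K_1$. The resulting coefficient is a Lipschitz function of $x$ with values in $C^1(\mathbb S^1)$. It is thus enough to treat a convolution kernel $b(\omega)|h|^{\sigma-2}$, where $b$ has mean zero and $\|b\|_{C^1}\leq1$. Now $k_r$ itself has integral zero, so
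$$|k_r*f|\leq Cr^{\alpha+\sigma},\qquad|\nabla k_r*f|\leq Cr^{\alpha+\sigma-1}.$$
The sum is bounded in $C^{0,\alpha+\sigma}(B)$. Multiplying by $\sigma$ gives the claim.
\end{proof}

\subsection{An averaging operator}
Fix a small $\rho<1/20$, with $10\rho$ less than the injectivity radius. Let $\chi$ be a smooth cutoff equal to $1$ on $[0,\rho/2]$ and supported in $[0,\rho)$. Define
$$Sf(p)=\frac\sigma{2\pi}\int_M\chi(d(p,q))\,d(p,q)^{\sigma-2}f(q)\,dA_{\hat g}(q).$$
The same formula defines $S$ on the torus $\cC/\mathbb Z$.

In normal coordinates on a ball $B_{5\rho}$, Lemma \ref{riesz} applies with
$$K_0=\frac1{2\pi}\sqrt{\det\hat g(y)}\;|\omega|_{\hat g(y)}^{\sigma-2}.$$
The mean of $K_0$ is $\frac1{2\pi}+O(\sigma)$ in $C^1$. So, for $f$ supported in $B_{3\rho}$,
\begin{equation}\label{Sloc}
Sf=I_\sigma f+O(\sigma\|f\|_{C^{0,\alpha}})\quad\text{in }C^{0,\alpha+\sigma}(B_{5\rho}).
\end{equation}
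Polar coordinates also give $S1=1+O(\sigma)$ in $C^1$.

\begin{lemma}\label{Sinv}
For small $\sigma$, the operator $S:C^{0,\alpha}_\beta(\Sigma)\to C^{0,\alpha+\sigma}_\beta(\Sigma)$ has a right inverse $S^{-1}$. Both are bounded independently of $\sigma$. The same holds on $\cC/\mathbb Z$, without weights.
\end{lemma}

\begin{proof}
Take a partition of unity $\gamma_i$ subordinate to balls $B_\rho(p_i)$, with bounded overlap and uniformly bounded derivatives. Let $\tilde\gamma_i$ equal $1$ on $B_{2\rho}(p_i)$ and have support in $B_{3\rho}(p_i)$. The bound on $S$ follows from \eqref{Sloc}. Using normal coordinates at $p_i$, set
$$Tu=\sum_i\tilde\gamma_if_i,\qquad f_i=(-\Delta)^{\sigma/2}(\gamma_iu).$$
By Lemma \ref{riesz}, $T$ is uniformly bounded.

The function $(1-\tilde\gamma_i)f_i$ and its gradient are at most $C\sigma(1+|x|)^{-2-\sigma}\sup|\gamma_iu|$. Its Riesz potential is therefore $O(\sigma\sup|\gamma_iu|)$ in $C^1(B_{5\rho})$. By \eqref{Sloc},
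$$S(\tilde\gamma_if_i)=\gamma_iu+O(\sigma\|\gamma_iu\|_{C^{0,\alpha+\sigma}}),$$
and the error is supported in $B_{4\rho}(p_i)$. Hence $\|ST-I\|\leq C\sigma$, and we take $S^{-1}=T(ST)^{-1}$.
\end{proof}

\subsection{Comparison with the mean curvature}
Let
$$N[X](p)=\frac{2\sigma}\pi\int_M\chi(d(p,\cdot))\,X^*\Omega_{X(p)}$$
be the part of $\cH_s$ that comes from nearby points.

\begin{proposition}\label{near}
If $\|d(X-X_*)\|_{C^{1,\alpha}(B_{10\rho})}<\eta$, then
$$\|N[X]-S(H[X])\|_{C^{0,\alpha+\sigma}(B_\rho)}\leq C\sigma .$$
\end{proposition}

\begin{proof}
Use oriented normal coordinates. Put $z=X(y)-X(x)$ and $n=\partial_1X\times\partial_2X$, and abbreviate $\chi=\chi(d(x,y))$. Then $X^*\Omega_{X(x)}=\Phi\,dy$, with $\Phi=z\cdot n(y)\,[z]^{-3-s}$. We have $z\cdot n(y)=O(|h|^2)$, and its $x$-gradient is $O(|h|)$. Thus
$$\Phi=\Phi_0|h|^{\sigma-2},\qquad|\Phi_0|\leq C,\qquad|\nabla_x\Phi_0|\leq C/|h| .$$
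Since $\partial_iX\cdot n=0$,
$$h\cdot\nabla_y\Phi=\sum_i\frac{h_i\,z\cdot\partial_in(y)}{[z]^{3+s}}-(3+s)(1+b)\Phi,\qquad b=\frac{z\cdot(DX(y)h-z)}{z\cdot z}.$$
Here $|b|\leq C|h|$ and $|\nabla_xb|\leq C$.

Integrate $\mathrm{div}_y(\chi\Phi h)$. The boundary term on $|h|=r$ is $O(r^\sigma)$ and disappears as $r\to0$. We get
\begin{equation}\label{parts}
(1+s)\int\chi\Phi=\sum_i\int\chi\frac{h_i\,z\cdot\partial_in(y)}{[z]^{3+s}}+\int\Phi\,\big(h\cdot\nabla_y\chi-(3+s)\chi b\big).
\end{equation}
For $x\in B_\rho$ we may insert in these integrals a cutoff $\tilde\gamma(y)$, equal to $1$ on $B_{2\rho}$ and supported in $B_{3\rho}$. The last integral then has a kernel of the type $K_1$ in Lemma \ref{riesz}, with $f=\tilde\gamma$.

For the first integral on the right, let $\Gamma(z)=z[z]^{-3-s}$. Take $f=\tilde\gamma\,\partial_in$ and
$$K=\chi\,\omega_i\,\Gamma(z/|h|),\qquad K_0=\omega_i\,\Gamma(DX(y)\omega).$$
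The vector $z/|h|-DX(y)\omega$ is $O(|h|)$ and has bounded $x$-gradient. As $\rho$ and $\eta$ are small, both arguments of $\Gamma$ are close to the real vector $DX_*(y)\omega$. So Lemma \ref{riesz} applies to each component. Moreover,
$$\sum_i\bar K_0\cdot\partial_in=\frac1{2\pi}\int_{\mathbb S^1}\frac{DX\omega\cdot Dn\,\omega}{[DX\omega]^{4}}\,d\omega+O(\sigma)=\frac12H[X]+O(\sigma)$$
in $C^{0,\alpha}$. To see the last equality for real $X$, note that the integrand is homogeneous of degree $-2$ in $\omega$. The linear change of variables $DX(y)$, whose Jacobian is $|n|$, turns the expression into the mean of the second fundamental form over the unit tangent circle. The equality extends to complex $X$ by analyticity.

Multiplying \eqref{parts} by $2\sigma/(\pi(1+s))$, we obtain
$$N[X]=\frac2{1+s}I_\sigma(\tilde\gamma H[X])+O(\sigma).$$
The result follows from \eqref{Sloc} and Lemma \ref{riesz} a).
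\end{proof}

We now separate the size of the perturbation from its order. For $\eps\in\C$ with $|\eps|<1$, define
$$\cG_\eps[X]=S(H[X]-1)+\frac\eps\sigma\Big(\cH_s[X]-1-S(H[X]-1)\Big).$$
Equation \eqref{eq} is $\cG_\sigma[X]=0$. We will solve $\cG_\eps[X]=0$ for all $\eps$ in a disc that does not depend on $\sigma$. Note that
\begin{equation}\label{split}
\cG_\eps[X]=S(H-1)+\frac\eps\sigma\big(N-SH+S1-1\big)+\frac{2\eps}\pi\int_M(1-\chi)\,X^*\Omega_{X(p)} .
\end{equation}

\begin{corollary}\label{bounded}
The map $(\eps,X)\mapsto\cG_\eps[X]\in C^{0,\alpha+\sigma}(M)$ is holomorphic for $|\eps|<1$ and $X\in\mathcal U$, and is bounded independently of $\sigma$. It is unchanged by translations and by rotations in $SO(3,\C)$ that keep $X$ in $\mathcal U$.
\end{corollary}

\begin{proof}
The first two terms in \eqref{split} are bounded by \eqref{Sloc} and Proposition \ref{near}. By \eqref{chord2}, the last integrand and its $p$-derivative are $O((1+d(p,q))^{-2-s})$. This is integrable, since $M$ has linear area growth. The invariance is clear from the formulas.
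\end{proof}

If $X$ is defined on a segment $J\times\mathbb S^1$ of $\cC$, we write $\cG^J_\eps[X]$ for \eqref{split} with the last integral restricted to that segment.

\begin{lemma}\label{compare}
Let $J\supset[t_0-2,t_0+2]$ be an interval. Let $X,Z:J\times\mathbb S^1\to\C^3$ have differentials within $\eta/2$ of $dD_{v_j}$ in $C^{1,\alpha}$. Suppose that the local $C^{1,\alpha}$ norm of $d(X-Z)$ at height $t$ is at most $\tau(1+|t-t_0|)$. Then
$$\|\cG^J_\eps[X]-\cG^J_\eps[Z]\|_{C^{0,\alpha+\sigma}(|t-t_0|\leq1)}\leq C\tau .$$
\end{lemma}

\begin{proof}
The first two terms in \eqref{split} are bounded holomorphic functions of $dX$ on $|t-t_0|\leq2$. By Cauchy's inequality they change by $O(\tau)$.

As we move linearly from $Z$ to $X$, the chord $z$ changes by $O(\tau(1+d)^2)$ and $dX(q)$ changes by $O(\tau(1+d))$, where $d=d(p,q)$. So the last integrand and its $p$-derivative change by $O(\tau(1+d)^{-1-s})$. This is integrable on $\cC$, uniformly for $s\geq3/4$.
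\end{proof}

\section{Analysis on the Ends}\label{ends}

\subsection{Periodic solutions}

\begin{proposition}\label{periodic}
There is $r>0$, independent of small $\sigma$, with the following property. For $|\eps|<r$ and $v\in\C^3$ with $|v-v_j|<r$, there is a solution
$$D_{\eps,v}=tv+P_{\eps,v}(t,\theta)\in\mathcal U$$
of $\cG_\eps=0$ on $\cC$. The map $(\eps,v)\mapsto P_{\eps,v}\in C^{2,\alpha}(\cC/\mathbb Z)$ is holomorphic and uniformly bounded, and $P_{0,v}=P_v$. For real $\eps$ and $v$, the image of $D_{\eps,v}$ is a periodic surface of revolution.
\end{proposition}

\begin{proof}
Assume $v_j=\ell_0e_3$, and let $\nu$ be the normal of $D_{\ell_0}$. For an even $1$-periodic function $u(t)$, consider $\cG_\eps[D_\ell+u\nu]$. The maps $t\mapsto t+1$, $\theta\mapsto\theta+\theta_0$ and $(t,\theta)\mapsto(-t,-\theta)$ act on $D_\ell+u\nu$ by rigid motions. So $\cG_\eps[D_\ell+u\nu]$ is again an even $1$-periodic function of $t$. Its $u$-derivative at $(\eps,\ell,u)=(0,\ell_0,0)$ is $SL$.

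The Jacobi fields independent of $\theta$ are spanned by $\phi_3$, which is odd, and $\psi_3$, which is unbounded. Hence the self-adjoint operator $L$ is invertible on even periodic functions. Averaging the operator of Lemma \ref{Sinv} over the above symmetries of $\cC/\mathbb Z$ gives a right inverse of $S$ on these functions.

Lemma \ref{ift} and Corollary \ref{bounded} now give a solution $u(\eps,\ell)$. It vanishes for $\eps=0$, because $\cG_0[D_\ell]=0$. We set
$$D_{\eps,v}=Q(v)\big(D_{[v]}+u(\eps,[v])\nu\big).\qedhere$$
\end{proof}

\subsection{Slowly varying ends}
For small $\eps$ and small $\xi=(w,y_1,\dots,y_k)\in\cB$, define
\begin{equation}\label{ansatz}
X_{\eps,\xi}=X_0+w\nu+\sum_j\zeta(t)\Big(y_j(t)+P_{\eps,\,v_j+y_j'(t)}(t,\theta)-P_{v_j}(t,\theta)\Big).
\end{equation}
Thus the $j$-th end follows the curve $a_j+tv_j+y_j(t)$. At each $t$ it has the shape of the periodic solution whose period vector is the velocity of this curve. We have
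\begin{equation}\label{close}
\|d(X_{\eps,\xi}-X_0)\|_{C^{1,\alpha}}+\sup\frac{|X_{\eps,\xi}-X_0|}{1+t}\leq C(|\eps|+\|\xi\|).
\end{equation}

\begin{proposition}\label{decay}
There is $r>0$, independent of small $\sigma$, such that
$$\cF(\eps,\xi)=\cG_\eps[X_{\eps,\xi}]$$
is a holomorphic and uniformly bounded map from $\{|\eps|<r,\ \|\xi\|<r\}$ to $C^{0,\alpha+\sigma}_\beta(\Sigma)$. Moreover, $\cF(0,0)=0$ and $D_\xi\cF(0,0)=SL\Lambda$.
\end{proposition}

\begin{proof}
Write $X=X_{\eps,\xi}$. By \eqref{close} and Corollary \ref{bounded}, we only have to estimate $\cG_\eps[X]$ on $|t-t_0|\leq1$ in the $j$-th end, for $t_0$ larger than a fixed constant. We compare $X$ with the exact solution
$$Z=a_j+y_j(t_0)-t_0y_j'(t_0)+D_{\eps,\,v_j+y_j'(t_0)} .$$
On $J=[t_0/2,3t_0/2]$ we have
\begin{align*}
X-Z={}&y_j(t)-y_j(t_0)-(t-t_0)y_j'(t_0)\\
&+P_{\eps,v_j+y_j'(t)}-P_{\eps,v_j+y_j'(t_0)}+w\nu+O(e^{-ct}).
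\end{align*}
There $|y_j'(t)-y_j'(t_0)|\leq Ct_0^{-\beta}|t-t_0|$, while $w$ and the higher derivatives of $y_j$ are $O(t_0^{-\beta})$. Lemma \ref{compare} gives
\begin{equation}\label{mid}
\cG^J_\eps[X]-\cG^J_\eps[Z]=O(t_0^{-\beta}).
\end{equation}

It remains to estimate the integrals outside $J\times\mathbb S^1$. The core of $\Sigma$ contributes $O(t_0^{-2-s})$. The rest of $\Sigma$ consists of finitely many tubes $J'\times\mathbb S^1$, on which $d(p,q)\geq c(t_0+|t|)$. On these tubes we need a cancellation. Fill each of them by
$$\Psi(t,\theta,\lambda)=(1-\lambda)X(t,0)+\lambda X(t,\theta),\qquad0\leq\lambda\leq1 .$$
The differential of $\Psi$ is bounded. For large $t_0$, \eqref{chord2} gives
$$\mathrm{Re}\,(\Psi-X(p))\cdot(\Psi-X(p))\geq c(t_0+|t|)^2.$$
Apply Stokes' theorem. The face $\lambda=0$ contributes nothing, and the faces at the endpoints of $J'$ have bounded area. Hence
$$\Big|\int_{J'\times\mathbb S^1}X^*\Omega_{X(p)}\Big|\leq C\int_{J'}\frac{dt}{(t_0+|t|)^{3+s}}+Ct_0^{-2-s}\leq Ct_0^{-\beta}.$$
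The same bound holds for the $p$-derivative. It also holds for $Z$ on the two components of $\cC\setminus(J\times\mathbb S^1)$.

Since $\cG_\eps[Z]=0$, these bounds and \eqref{mid} give $\cG_\eps[X]=O(t_0^{-\beta})$ in $C^{0,\alpha+\sigma}$. The last two assertions follow from $\cG_0=S(H-1)$ and $P_{0,v}=P_v$.
\end{proof}

\section{Constant Nonlocal Mean Curvature near $\Sigma$}\label{main}

\subsection{Existence}

\begin{proof}[\bf Proof of the Main Theorem]
By Proposition \ref{lin} and Lemma \ref{Sinv}, $G=G_0S^{-1}$ is a uniformly bounded right inverse of $SL\Lambda$. Let $\kappa$ range over the complexification of the kernel $\mathcal K\cong\R^{3k}$ of Theorem \ref{kmp}. Apply Lemma \ref{ift} to $\cF(\eps,\kappa+\xi)$, with parameter $(\eps,\kappa)$. We obtain $r'>0$, independent of $\sigma$, and a holomorphic $f(\eps,\kappa)$ for $|\eps|,|\kappa|<r'$, such that
\begin{equation}\label{sol}
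\cF\big(\eps,\kappa+Gf(\eps,\kappa)\big)=0,\qquad\|f(\eps,\kappa)\|\leq C(|\eps|+|\kappa|^2).
\end{equation}
The bound is quadratic in $\kappa$ because $L\Lambda\kappa=0$.

For $\sigma<r'$ we may take $\eps=\sigma$. For real $\kappa$, let
$$\xi=\kappa+Gf(\sigma,\kappa),\qquad X=X_{\sigma,\xi},\qquad\Sigma_{s,\kappa}=X(\Sigma).$$
Then $X$ is a real element of $\mathcal U$ that solves \eqref{eq}. Its image is connected and properly embedded, so it bounds a set $E$ on the side determined by the orientation. This proves i), and ii) follows from \eqref{close}.

By \eqref{asy} and \eqref{ansatz}, on the $j$-th end we have
\begin{equation}\label{limit}
X=a_j+y_j^0+D_{\sigma,\,v_j+y_j^1}+O(t^{-s})
\end{equation}
in $C^{2,\alpha}$. Together with Proposition \ref{periodic}, this proves iii).

Next we show that the surfaces are distinct. Let $\mathcal A\xi=(y_j^0,y_j^1)_j$. By nondegeneracy, $\mathcal A$ is injective on $\mathcal K$. By \eqref{sol} and Cauchy's inequality, $\|\partial_\kappa f\|\leq C(r+\sigma/r)$ on $|\kappa|\leq r$, for $r<r'/2$. Fix $r$ small and then take $\sigma$ small. Then $\kappa\mapsto\mathcal A\xi$ is injective on $B=\{|\kappa|<r\}$. The profile of $D_{\sigma,v}$ is even and $C^2$-close to that of an unduloid. So the necks of the periodic surface in \eqref{limit} are centered exactly at the points $a_j+y_j^0+\mathbb Z(v_j+y_j^1)$. As $\mathcal A\xi$ is small, it is determined by the set $\Sigma_{s,\kappa}$.

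Finally, we prove smoothness. Near any boundary point, $E$ agrees with the subgraph of a compactly supported function $u\in C^{2,\alpha}$. The nonlocal mean curvatures of the two sets differ there by a smooth function of $(x,u(x))$. Fall \cite[Section 1.1]{F2} proved that a Lipschitz graph whose nonlocal mean curvature is locally $C^{m,\gamma}$, with $m\geq1$, is locally $C^{m+1,\gamma'}$ for some $\gamma'>0$. By induction $u$ is smooth near the point.
\end{proof}

\subsection{The rate of convergence}

\begin{proof}[\bf Proof of Theorem \ref{rate}]
Here $s$ is fixed. Let $\mathbf e_i$ be the direction of the $i$-th end. Let $\mu_i>0$ be the mean volume per unit length enclosed by its periodic limit. Choose $j$ with $\mu_j$ minimal, and let $Z$ be the periodic limit in \eqref{limit}.

Suppose that this end has a parametrization $X$ with $X-Z=o(t^{-2-s})$ in $C^{2,\alpha}$. Let $p=(t_0,0)$ with $t_0\to\infty$, and put $R=|X(p)|$. The integral of $\Omega_{X(p)}$ over $\Sigma_{s,\kappa}$ equals that of $\Omega_{Z(p)}$ over $Z(\cC)$, since both surfaces solve \eqref{eq}. By Lemma \ref{compare}, the contributions of the half-tubes $t\geq t_0/2$ differ by $o(R^{-2-s})$.

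Close the two remaining surfaces by discs at $t=t_0/2$. The integrals over the two discs also differ by $o(R^{-2-s})$. By Stokes' theorem, so do the integrals of $|y-X(p)|^{-3-s}$ and $|y-Z(p)|^{-3-s}$ over the two enclosed regions.

Multiply these two integrals by $R^{2+s}$ and let $R\to\infty$. The portion $0\leq t\leq t_0/2$ of the $j$-th end gives the same limit in both. What is left is
$$\sum_{i\neq j}\mu_i\int_0^\infty\frac{d\tau}{|\mathbf e_j-\tau\mathbf e_i|^{3+s}}=\mu_j\int_0^\infty\frac{d\tau}{(1+\tau)^{3+s}} .$$
Each term on the left is at least the right-hand side, and there are $k-1\geq2$ terms. This is a contradiction.
\end{proof}

\section{Examples of Every Genus}\label{genus}

Theorem \ref{examples} follows from the Main Theorem and the next proposition, which concerns only classical CMC surfaces.

\begin{proposition}\label{exist}
For $g$ and $k$ as in Theorem \ref{examples}, there is an admissible nondegenerate surface of genus $g$ with $k$ ends.
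\end{proposition}

We use the end-to-end construction of Ratzkin \cite{R}, see also Jleli and Pacard \cite{JP}. Its use to produce higher genus from triunduloids was proposed in \cite{GKS}. We give the argument because we need embeddedness, nondegeneracy and distinct directions at the same time.

\subsection{The building blocks}
The \emph{force} of an end with period vector $v$ and neck radius $r_0$ is $F(v)=\pi r_0(2-r_0)\,v/|v|$. By Section \ref{und}, $F$ is a diffeomorphism onto $\{0<|F|<\pi\}$. We denote its inverse by $v(F)$. The forces of the ends of a CMC surface add up to zero \cite{KKS}.

There is an admissible triunduloid $Y$ whose ends make angles close to $2\pi/3$, see \cite{K} or \cite{T}. By \cite{GKKRS} and Theorem \ref{kmp}, the nearby triunduloids form a $9$-dimensional manifold. They are admissible by \eqref{chord2}.

Consider on this manifold the map with values $(a_1,F_1,F_2)\in\R^9$. By the classification in \cite{GKS}, at most two congruence classes of triunduloids have three given necksizes. The forces and $a_1$ then fix the rigid motion up to countably many choices. So the fibers are countable. By the constant rank theorem, the map is a local diffeomorphism at a dense set of points, and we take $Y$ to be one of them.

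Thus for every triple $F$ with sum zero, close to the forces of $Y$, and every $x\in\R^3$, there is a triunduloid with these forces and with $a_j=x+b_j(F)$, where $b_j$ is smooth. The same holds near $-Y$. We call these surfaces \emph{blocks}.

\subsection{A balanced graph}
Let $T$ be a planar triangle whose exterior normals, multiplied by the lengths of the sides, are the forces of $Y$. It is acute. The translates of $T$ and $-T$ tile the plane along a lattice. We choose a convex polygon $\Pi$ made of tiles.
\begin{itemize}
\item If $g=0$, then $\Pi$ is a strip of $k-2$ consecutive triangles between two adjacent lattice lines.
\item If $g\geq1$, then $\Pi$ is the hexagon whose lattice points form three rows, with $g+1$, $g+2$ and $g+1$ points.
\end{itemize}
In both cases there are $g$ interior lattice points and $k$ boundary sides of tiles. Move the boundary lattice points slightly, so that each becomes a strict corner of a convex polygon. The triangles remain acute.

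Let $x_i$ be the circumcenter of the $i$-th triangle. Join the circumcenters of adjacent triangles by edges. Through each boundary side draw an exterior normal ray from the circumcenter. Since the triangles are acute and the polygon is strictly convex, we obtain an embedded graph. It has first Betti number $g$, and $k$ rays in distinct directions.

To an edge or ray $e$ at $x_i$ we assign the force $F_{ie}$, equal to the exterior normal of the corresponding side times its length. Then, for some numbers $\lambda_e>0$,
\begin{equation}\label{graph}
\sum_eF_{ie}=0,\qquad F_{ie}+F_{i'e}=0,\qquad x_{i'}-x_i=\lambda_e\,v(F_{ie}),
\end{equation}
at each vertex $i$ and for each edge $e=(i,i')$.

\begin{lemma}\label{subm}
The linearization of \eqref{graph} with respect to $x_i,F_{ie}\in\R^3$ is surjective.
\end{lemma}

\begin{proof}
Given the variations of the $x_i$, the last two groups of linearized equations are solved uniquely by the variations of the forces on the edges. At a vertex with a ray, the first equation is solved by varying the force on that ray. For $g\leq1$ every vertex has a ray.

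For $g\geq2$, each of the two strips of $\Pi$ consists of triangles $T_1,\dots,T_{2g+1}$. Those without a ray are $T_3,T_5,\dots,T_{2g-1}$. Moving the vertex of $T_{2l}$ changes the sum of forces at $T_{2l+1}$ by an invertible linear map. It affects no other vertex without a ray, except possibly $T_{2l-1}$. So we can solve the remaining equations successively, for $l=g-1,\dots,1$.
\end{proof}

\subsection{Gluing the blocks}

\begin{proof}[\bf Proof of Proposition \ref{exist}]
For large $m$, let $m_e$ be an integer nearest to $m\lambda_e$. Place at $mx_i$ the block with forces $F_{ie}$. The two ends corresponding to an edge are asymptotic to the same unduloid if
\begin{equation}\label{match}
F_{ie}+F_{i'e}=0,\qquad mx_{i'}+b_{i'e}=mx_i+b_{ie}+m_e\,v(F_{ie}).
\end{equation}
After division by $m$, the second equation converges in $C^1$ to the last equation of \eqref{graph}. By Lemma \ref{subm} we can solve \eqref{match}, keeping $\sum_eF_{ie}=0$, with parameters converging to those of the graph. The linearization of this system has a uniformly bounded right inverse.

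Join the matching ends by a cutoff at the middle of each edge. We get a surface $\Sigma^m$ of genus $g$, with $k$ free ends and with necks of length comparable to $m$. It has $H=1$, except for an error $O(e^{-cm})$ at the middles of the necks.

This surface satisfies \eqref{chord} uniformly in $m$. Indeed, at bounded distances it is exponentially close to a single block. At large distances it stays within bounded distance of $m$ times a small perturbation of our graph.

Define $\cB_\delta$ and $\cE^{0,\alpha}_\delta$ on $\Sigma^m$, with weight $1$ on the cores and necks. Use \eqref{ansatz} on the free ends, with $\eps=0$. The map $\xi\mapsto H[X_{0,\xi}]-1$ is holomorphic and uniformly bounded from a fixed ball of $\cB_\delta$ to $\cE^{0,\alpha}_\delta$. Its derivative at $0$ is $L\Lambda$. We construct a right inverse of norm $O(m^C)$ in three steps. Let $\|f\|=1$.

First, on each neck apply Lemma \ref{half} to $f$, cut off near the two extremities. Cut off the solution in the same way. It has size $O(m^4)$. The remaining error has size $O(m^4)$ and decays exponentially with the distance to the cores.

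Second, split this error at the middles of the necks, and solve on each block by Theorem \ref{kmp}. On each end of a block, the solution is exponentially asymptotic to the Jacobi field given by a variation of the position and period vector of the unduloid.

Third, add Jacobi fields tangent to the families of blocks, so that these variations satisfy the linearization of \eqref{match}. By Lemma \ref{subm} this can be done with fields of size $O(m^C)$. On each neck, the two solutions are now asymptotic to the same Jacobi field. Patching them at the middle leaves an error $O(m^Ce^{-cm})$, which a Neumann series removes.

The contraction principle now gives $\xi=O(m^Ce^{-cm})$ with $H[X_{0,\xi}]=1$. By \eqref{chord2} the resulting surface is embedded. Its ends are noncylindrical and have distinct directions, so it is admissible.

The derivative at this $\xi$ is still surjective. Hence every smooth compactly supported function on the new surface is $Lu$ for some $u$ which, with its gradient, grows at most linearly. An $L^2$ Jacobi field decays exponentially \cite{KMP}. By Green's formula it is orthogonal to all such $Lu$, so it vanishes. Thus the surface is nondegenerate.
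\end{proof}

\end{document}
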